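\documentclass{amsart}
\usepackage{amssymb, mathtools, enumerate, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fd{\mathfrak{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Varieties over $\FF_p$ which do not lift to $\QQ$]{Abelian varieties and K3 surfaces over $\FF_p$\\ which do not lift to $\QQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
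Every elliptic curve over $\FF_p$ is the reduction of an elliptic curve over $\QQ$. The analogous statement for abelian varieties of large dimension is expected to fail because of the Bombieri--Lang conjecture.

We prove unconditionally that it fails, for every prime $p$ and in every dimension $g\ge 5$. The obstruction is local, and for odd $p$ we determine exactly when it occurs: all abelian varieties of dimension $g$ over $\FF_p$ lift to $\ZZ_p$ if and only if $g\le 3$, or $g=4$ and $p\equiv\pm1\pmod{24}$. For every $p>6000$ we also construct a K3 surface over $\FF_p$ which does not lift to $\ZZ_p$.
\end{abstract}

\maketitle

Throughout, $p$ is a prime. A smooth proper variety over $\FF_p$ \emph{lifts to $\ZZ_p$} if it is the special fibre of a smooth proper algebraic space over $\ZZ_p$, and it \emph{lifts to $\QQ$} if the same holds over $\ZZ_{(p)}$. For an abelian variety we ask that the lift be an abelian scheme. Thus an abelian variety lifts to $\QQ$ exactly when it is the reduction of an abelian variety over $\QQ$ with good reduction at $p$. No polarization is prescribed.

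An elliptic curve lifts to $\QQ$, since one can lift the coefficients of its equation. So does a smooth quartic surface.

\begin{question}\label{question}
Does every abelian variety over $\FF_p$ lift to $\QQ$? Does every K3 surface?
\end{question}

The strongest result that we know on this problem concerns principal polarizations.

\begin{theorem}[{Loughran--Sankaran \cite[Theorems 1.1, 1.2]{LS}}]\label{thm:LS}
Every principally polarized abelian threefold over $\FF_p$ lifts to $\QQ$ together with its polarization. If the Bombieri--Lang conjecture holds and $g\ge 7$, the same statement in dimension $g$ is false for all but finitely many $p$.
\end{theorem}

Loughran and Sankaran ask for an unconditional version of the second assertion \cite[\S 1.4]{LS}. We treat the problem without polarization, and answer both parts of Question~\ref{question} in the negative.

\subsection*{The local problem}

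A variety which lifts to $\QQ$ lifts to $\ZZ_p$. In \cite{LS} this local condition is guaranteed by the principal polarization, because the moduli stack is then smooth \cite[\S 2.4]{Oort71}. In general, abelian varieties and K3 surfaces have formal lifts over $\ZZ_p$, but an algebraic lift must carry a polarization. When $p$ divides the degree, the moduli space may fail to be smooth, and an $\FF_p$-point need not come from a $\ZZ_p$-point.

The difficulty is to make this happen for \emph{all} the polarizations of one variety. An abelian variety of dimension $g$ over $\FF_p$ has N\'eron--Severi rank at least $g$, so for $g\ge2$ there are infinitely many non-proportional polarizations to exclude.

\subsection*{Known and new results}

Every polarized abelian variety lifts to characteristic $0$, by work of Mumford and of Norman and Oort \cite{NO}. Over a perfect field $k$ of odd characteristic, Norman \cite{Norman} showed that the ring $W(k)[\sqrt p]$ suffices. An example of Ogus shows that $W(k)$ does not suffice when the polarization is prescribed, see \cite{Norman}. There are also abelian varieties with no lift having prescribed endomorphisms \cite{CCO}, and supersingular threefolds with no lift to $W(\bar\FF_p)$ isogenous to the cube of an elliptic curve \cite[Theorem 4.8]{LO}. These negative results impose extra structure on the lift. The following one does not.

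\begin{theorem}\label{thm:ab}
For every prime $p$ and every $g\ge5$ there is an abelian variety of dimension $g$ over $\FF_p$ which does not lift to $\ZZ_p$, and hence does not lift to $\QQ$.
\end{theorem}

For odd $p$ we find all the dimensions in which there is a local obstruction.

\begin{theorem}\label{thm:sharp}
Let $p$ be odd and $g\ge 1$. The following are equivalent.
\begin{itemize}
\item Every abelian variety of dimension $g$ over $\FF_p$ lifts to $\ZZ_p$.
\item Either $g\le3$, or $g=4$ and $p\equiv\pm1\pmod{24}$.
\end{itemize}
\end{theorem}

\subsection*{K3 surfaces}

Deligne \cite{Deligne} proved that a K3 surface over an algebraically closed field $k$ has a projective lift over a finite extension of $W(k)$. For $p>3$ one can take $W(k)$ itself, by work of Ogus \cite{Ogus79, Ogus83}. This is no longer true for twisted forms.

\begin{theorem}\label{thm:K3}
For every prime $p>6000$ there is a K3 surface over $\FF_p$ which does not lift to $\ZZ_p$, and hence does not lift to $\QQ$. It is a twisted form of the superspecial K3 surface, and its Picard group has rank $1$.
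\end{theorem}

\begin{remark}
Our abelian varieties have no principal polarization, so the question of \cite{LS} for principally polarized varieties remains open. We do not claim that the varieties which lift to $\ZZ_p$ by Theorem~\ref{thm:sharp} also lift to $\QQ$. We have not determined the smallest dimension of a counterexample for $p=2$, nor tried to optimize the bound $6000$.
\end{remark}

\section{A lifting criterion}

Put $R=\ZZ_p[F,V]/(FV-p)$. A \emph{lattice} is an $R$-module $M$ which is free of finite rank over $\ZZ_p$. Its dual $M^t=\Hom_{\ZZ_p}(M,\ZZ_p)$ is a lattice, with $F$ acting as the transpose of $V$ and vice versa. We use the same notation for duals of $R[1/p]$-modules.

For an abelian variety $A$ over $\FF_p$, let $M(A)=H^1_{\rm crys}(A/\ZZ_p)$. This is a lattice, $M(A^t)=M(A)^t$, and the Hodge filtration of $M(A)/pM(A)$ is $VM(A)/pM(A)$. We use the following standard facts.

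\begin{enumerate}[(A)]
\item (Honda--Tate theory \cite{Waterhouse, WM}.) Frobenius acts semisimply on $M(A)[1/p]$. A monic integer polynomial whose roots are non-real of absolute value $\sqrt p$ is the characteristic polynomial of Frobenius of some $A$. Every lattice of full rank in $M(A)[1/p]$ is isomorphic to $M(B)$ for some $B$ isogenous to $A$.

\item (Tate's theorem at $p$ \cite{WM}.) We have $\Hom(A,B)\otimes\ZZ_p=\Hom_R(M(B),M(A))$. For $B=A^t$, symmetric homomorphisms correspond to skew-symmetric maps.

\item (Crystalline Dieudonn\'e theory \cite{Messing, BBM, BO}.) The Hodge filtration of a formal lift of $A$ to $\ZZ_p$ is a direct summand of $M(A)$ lifting $VM(A)/pM(A)$. The dual lift gives its annihilator, and homomorphisms of lifts respect these summands. If $p$ is odd, every such summand comes from a formal lift, and a homomorphism respecting the summands lifts.
\end{enumerate}

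\subsection{Layers}

A finite $R/pR$-module $N$ is \emph{exact} if $\ker F=VN$, or equivalently if $\rk F+\rk V=\dim N$. These are the Dieudonn\'e modules of truncated Barsotti--Tate groups of level $1$. The condition says that the periodic complex with differentials $F,V$ is acyclic. Hence, if two terms of a short exact sequence are exact modules, so is the third. Direct summands of exact modules are exact, and $M/pM$ is exact for every lattice $M$.

Let $M$ be a lattice and $D=M[1/p]$. A \emph{form} is a non-degenerate alternating pairing $\psi\colon D\times D\to\QQ_p$ such that $\psi(Fx,y)=\psi(x,Vy)$. If a form exists and $\dim D=2g$, then $\det F=\det V=\pm p^g$.

Let $M^\vee\subset D$ be the dual of $M$ with respect to $\psi$. It is a lattice isomorphic to $M^t$. For $i\in\ZZ$ put $\Lambda_i=M\cap p^iM^\vee$, and let $M_i$ be the image of $\Lambda_i$ in $M/pM$. The \emph{layers} of $(M,\psi)$ are the $R$-modules
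\[
N_i=M_i/M_{i+1}=\Lambda_i/(\Lambda_{i+1}+p\Lambda_{i-1}).
\]
The second expression shows that the $i$-th layer of $M$ is isomorphic to the $(-i)$-th layer of $M^\vee$.

As a $\ZZ_p$-module, $M$ has a Jordan decomposition: it is an orthogonal sum of submodules $P_j$ on which $p^{-j}\psi$ is unimodular. Then $M_i=\bigoplus_{j\ge i}P_j/pP_j$. Thus $p^{-i}\psi$, restricted to $\Lambda_i$, induces a symplectic form on $N_i$ for which $F$ and $V$ are adjoint. In particular $N_i$ has even dimension, and $F,V$ have the same rank on it.

\begin{definition}
The form $\psi$ is \emph{good} for $M$ if all the layers are exact, or equivalently if all the $M_i$ are exact.
\end{definition}

Goodness only depends on the lattice $M^\vee$, so it is an open condition on $\psi$. It is invariant under scaling by $\QQ_p^*$. A form is good for $M$ if and only if it is good for $M^\vee$, so $M$ has a good form if and only if $M^t$ has one.

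\begin{lemma}\label{lem:easy}
Assume that every non-zero layer, with at most one exception, has dimension $2$ and is not killed by $F$. Then $\psi$ is good. In particular, $\psi$ is good if $M^\vee=M$.
\end{lemma}

\begin{proof}
On a layer of dimension $2$ with $F\neq0$ we have $\rk F=\rk V=1$, because $FV=0$. So it is exact. The remaining layer is exact because $M/pM$ is.
\end{proof}

\subsection{Good forms and lifts}

Let $H\subset D$ be a Lagrangian subspace. A lattice $\Lambda\subset D$ of full rank is \emph{adapted} to $H$ if
\[
V\Lambda=(\Lambda\cap H)+p\Lambda .
\]
Both sides have index $p^g$ in $\Lambda$, so either inclusion implies equality. This is the strong divisibility of Fontaine and Laffaille \cite{FL}, and the first half of the next proof is an instance of the strictness of morphisms in their theory.

\begin{lemma}\label{lem:adapted}
The form $\psi$ is good for $M$ if and only if $M$ is adapted to some Lagrangian.
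\end{lemma}

\begin{proof}
Suppose that $M$ is adapted to $H$. If $x\in M^\vee\cap H$, then $\psi(Fx,M)=\psi(x,VM)\subset p\ZZ_p$. So $Fx\in pM^\vee$, that is, $x\in VM^\vee$. Hence $M^\vee$ is adapted. An intersection of two adapted lattices is adapted, since the inclusion $\supset$ is clear. So is a sum, since the inclusion $\subset$ is clear. Therefore $\Lambda=\Lambda_i+pM$ is adapted, and
\[
\Lambda\cap VM=\Lambda\cap\bigl((M\cap H)+pM\bigr)=(\Lambda\cap H)+pM=V\Lambda+pM.
\]
This says that $\ker F=VM_i$ on $M_i=\Lambda/pM$.

Conversely, let $\psi$ be good. By increasing induction on $i$ we modify a Jordan decomposition so that each $P_i$ has a Lagrangian direct summand $L_i\subset VM$. Assume this done for $j<i$ and put $Q=\bigoplus_{j\ge i}P_j$, so that $Q\subset\Lambda_i$ and $Q/pQ=M_i$.

Since $N_i$ is exact, $VN_i$ is Lagrangian in $N_i$. Choose $x_1,\dots,x_{2d}\in Q$ mapping to a basis of $N_i$, such that the classes of $x_1,\dots,x_d$ in $M_i$ lie in $VM_i$. Replace $P_i$ by the span of $x_1,\dots,x_{2d}$, and the later $P_j$ by a Jordan decomposition of its orthogonal complement in $Q$. The vectors $x_1,\dots,x_d$ belong to $VM$ and span a Lagrangian of $P_i/pP_i$. By smoothness of the Lagrangian Grassmannian, this lifts to a Lagrangian summand $L_i\subset P_i$. We have $L_i\subset VM$ because $pM\subset VM$.

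Finally, $M$ is adapted to $H=\bigoplus_iL_i[1/p]$, because $M\cap H=\bigoplus_i L_i\subset VM$.
\end{proof}

\begin{proposition}\label{prop:crit}
If an abelian variety $A$ over $\FF_p$ lifts to $\ZZ_p$, then $M(A)$ has a good form. The converse holds if $p$ is odd.
\end{proposition}

\begin{proof}
Write $M=M(A)$. A symmetric isogeny $\lambda\colon A\to A^t$ induces a skew-symmetric injection $M^t\to M$, whose inverse defines a form $\psi_\lambda$.

Suppose that $A$ lifts. A polarization of the generic fibre extends to the abelian scheme and reduces to a symmetric isogeny $\lambda$. By (C), the Hodge filtration of the lift spans a Lagrangian for $\psi_\lambda$ to which $M$ is adapted. So $\psi_\lambda$ is good by Lemma~\ref{lem:adapted}.

Conversely, suppose that $p$ is odd and that $M$ has a good form. Polarizations are $p$-adically dense among symmetric homomorphisms, as one sees by adding $p^n$ times a fixed polarization. By (B) and the openness of goodness, there is a polarization $\lambda$ such that $\psi_\lambda$ is good. Let $H$ be as in Lemma~\ref{lem:adapted}. By (C), the summand $M\cap H$ defines a formal lift of $A$ to which $\lambda$ lifts. The pullback of the Poincar\'e bundle along $(1,\lambda)$ is ample, so this lift is algebraizable.
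\end{proof}

\section{Non-liftable abelian varieties}\label{sec:non}

In this section we prove Theorem~\ref{thm:ab} and one implication of Theorem~\ref{thm:sharp}.

Let $E=\QQ_p(\pi)$ be a finite extension of $\QQ_p$, with ring of integers $\cO_E$, maximal ideal $\fm$, normalized valuation $v$, ramification index $e$ and residue degree $f$. Assume that $r=v(\pi)$ satisfies $0<r<e$ and $\gcd(r,e)=1$. We make $E$ an $R$-module by $F=\pi$, $V=p/\pi$. For $f=1$, the next lemma is a version of Oort's result on simple $p$-kernels \cite{Oort05}.

\begin{lemma}\label{lem:div}
The dimension of an exact submodule $N\subset\cO_E/p\cO_E$ is divisible by $e$.
\end{lemma}

\begin{proof}
For $0\le s<e$, let $n_s$ be the dimension over $\FF_p$ of the $s$-th graded piece of $N$ for the filtration by powers of $\fm$. If $s+r<e$, multiplication by $F$ gives $n_s\le n_{s+r}$. If $s+r\ge e$, an element of $N$ of valuation $s$ is killed by $F$. It is then equal to $Vy$ for some $y\in N$, necessarily of valuation $s+r-e$. Hence $n_s\le n_{s+r-e}$. Since $r$ generates $\ZZ/e\ZZ$, all the $n_s$ are equal.
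\end{proof}

\begin{proposition}\label{prop:non}
Let $A$ be an abelian variety over $\FF_p$ with $M(A)[1/p]=E\oplus E^t\oplus D_0$. Assume that $E\not\simeq E^t$, that neither occurs in $D_0$, and that one of the following holds.
\begin{enumerate}[\rm(a)]
\item $f=1$ and $2\le r\le e-2$.
\item $e=f=2$.
\end{enumerate}
Then some abelian variety isogenous to $A$ does not lift to $\ZZ_p$.
\end{proposition}

\begin{proof}
Put $\Lambda=\ZZ_p+\fm^2$ in case (a) and $\Lambda=\ZZ_p+\fm$ in case (b). In both cases $\Lambda$ is stable under $F,V$ and has index $p$ in $\cO_E$. Choose a lattice $\Gamma$ of full rank in $D_0$ and put
\[
M=\cO_E\oplus\Lambda^t\oplus\Gamma .
\]
By (A) and Proposition~\ref{prop:crit}, it suffices to show that $M$ has no good form.

Suppose that $\psi$ is good. The lattice $M^\vee$ is isomorphic to $M^t=\cO_E^t\oplus\Lambda\oplus\Gamma^t$, and isomorphisms respect isotypic components. So $M^\vee$ is the direct sum of $a\Lambda\subset E$, for some $a\in E^*$, and of a lattice in $E^t\oplus D_0$. The image of $\cO_E\cap p^ia\Lambda$ in $\cO_E/p\cO_E$ is therefore a direct summand of $M_i$, and is exact.

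Choose a $\ZZ_p$-basis $(x_j)$ of $\cO_E$ and integers $m_j$ such that $(p^{m_j}x_j)$ is a basis of $a\Lambda$. The image above has dimension $\#\{j\mid i+m_j\le0\}$. By Lemma~\ref{lem:div}, every value of $m_j$ occurs with multiplicity divisible by $e$.

In case (a) there are only $e$ indices, so $a\Lambda=p^m\cO_E$ for some $m$. Then $\Lambda$ is a proper ideal of $\cO_E$ containing $1$, which is absurd. In case (b) we get that $\sum m_j$ is even. On the other hand, comparing indices gives $\sum m_j=2v(a)+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
Let $g\ge5$ be odd. The polynomial $y^2+p^2y+p^g$ has negative discriminant. By (A), there is an abelian variety $A$ of dimension $g$ with characteristic polynomial
\[
x^{2g}+p^2x^g+p^g .
\]
Over $\QQ_p$ this factors as $(x^g-\alpha)(x^g-\beta)$, where $\alpha$ and $\beta$ have valuations $2$ and $g-2$. The first factor defines a field $E$ with $e=g$, $f=1$, $r=2$. The second defines $E^t$, which has a different slope. So case (a) of Proposition~\ref{prop:non} applies to $A$. It also applies to the product of $A$ with an elliptic curve, which gives the even dimensions.
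\end{proof}

\begin{proposition}\label{prop:four}
If $p$ is odd and $p\not\equiv\pm1\pmod{24}$, some abelian fourfold over $\FF_p$ does not lift to $\ZZ_p$.
\end{proposition}

\begin{proof}
There is $n\in\{8,12\}$ such that $p\nmid n$ and $p\not\equiv\pm1\pmod n$. Let $A$ have characteristic polynomial $p^4\Phi_n(x^2/p)$, where $\Phi_n$ is the cyclotomic polynomial. Its roots satisfy $\pi^2=p\zeta$, with $\zeta$ a primitive $n$-th root of unity.

Since $p$ has order $2$ modulo $n$, the field $E=\QQ_p(\pi)$ has $e=f=2$ and $r=1$. We have $(p/\pi)^2=p\zeta^{-1}$, and $\zeta^{-1}$ is different from the conjugates $\zeta,\zeta^p$ of $\zeta$ over $\QQ_p$. Thus $E\not\simeq E^t$ and $M(A)[1/p]=E\oplus E^t$. Apply case (b) of Proposition~\ref{prop:non}.
\end{proof}

\section{Lifts in dimension at most $4$}

In this section $p$ is odd. Let $A$ be an abelian variety over $\FF_p$ of dimension $g$, where $g\le3$, or $g=4$ and $p\equiv\pm1\pmod{24}$. We are going to show that $M(A)$ has a good form. By Proposition~\ref{prop:crit} and \S\ref{sec:non}, this will prove Theorem~\ref{thm:sharp}.

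\begin{lemma}\label{lem:dev}
Let $M$ be a lattice such that $M[1/p]=D'\oplus D''$ as $R$-modules. If $M'=M\cap D'$ and $M''=M/M'$ have good forms $\psi'$ and $\psi''$, then $\psi_n=p^n\psi'\oplus\psi''$ is good for $M$ when $n$ is large.
\end{lemma}

\begin{proof}
The filtration $M_i$ makes sense for any non-degenerate alternating pairing on a free $\ZZ_p$-module. It is locally constant in the pairing and compatible with orthogonal sums.

Write $M=M'\oplus C$ as $\ZZ_p$-modules, and identify $C$ with $M''$. The restriction of $\psi_n$ to $C$ tends to $\psi''$. For large $n$, the orthogonal complement of $C$ in $M$ is the graph of a map $\theta_n\colon M'\to pC$, and $\theta_n\to0$. For $x,y\in M'$ we have
\[
p^{-n}\psi_n(x+\theta_nx,y+\theta_ny)=p^{-n}\psi_n(x+\theta_nx,y)\longrightarrow\psi'(x,y).
\]
It follows that $M_i=M'_{i-n}\oplus M''_i$ as vector spaces, for large $n$ and all $i$.

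Enlarging $n$, for each $i$ we have either $M''_i=0$ or $M'_{i-n}=M'/pM'$. In the first case $M_i=M'_{i-n}$. In the second case $M_i$ is an extension of $M''_i$ by $M'/pM'$. In both cases it is exact.
\end{proof}

\subsection{Set-up and notations}

The module $M(A)[1/p]$ is semisimple and carries a form. Consider first the part on which $F^2=p$. There the form is the trace of an alternating $\QQ_p(\sqrt p)$-bilinear pairing, so this part is a sum of copies of $\QQ_p(\sqrt p)^2$. A lattice in $\QQ_p(\sqrt p)^2$ is free over $\ZZ_p[\sqrt p]$. It is therefore self-dual for the trace of a suitable multiple of the determinant, and has a good form.

Group the other simple summands with their duals. We obtain a sum of algebras $K=\QQ_p[F]$ on which $F\mapsto V$ defines a non-trivial involution $x\mapsto\bar x$. The fixed ring $K^+$ is a field, and $K$ is either a quadratic extension of $K^+$ or $K^+\times K^+$. By Lemma~\ref{lem:dev}, it is enough to prove that every lattice $M$ of full rank in such a $K$ has a good form.

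Put $h=[K^+:\QQ_p]\le g$ and $\tau=F+V$. Let $\cO,\fm,\fd,e$ be the ring of integers, maximal ideal, different and ramification index of $K^+$. Fix $\delta\in K^*$ with $\bar\delta=-\delta$, and define
\[
\omega(x,y)=\frac{x\bar y-\bar xy}{\delta},\qquad
\psi_a=\Tr_{K^+/\QQ_p}(a\,\omega)\quad\text{for }a\in (K^+)^*.
\]
The pairing $\omega$ is alternating and $K^+$-bilinear, and each $\psi_a$ is a form.

Two lattices are always self-dual for some $\psi_a$, and hence have a good form. The first is the maximal order $\cO_K$, which is free over $\cO$. The second is the image $\bar R$ of $R$ in $K$. Indeed, $\bar R$ is free over $\ZZ_p[\tau]$ with basis $1,F$, and the trace dual of the monogenic order $\ZZ_p[\tau]$ is principal.

Multiplying $M$ by an element of $K^*$ does not change its isomorphism class. Some element of $M$ generates $\cO_KM$, because a group is not a union of two proper subgroups. So we may assume that
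\[
1\in M,\qquad\bar R\subset M\subset\cO_K .
\]

\subsection{The case $h\le3$}

For $h=1$ there is a single non-zero layer, and nothing to prove. Give the compact group $G=(K^+)^*/p^{\ZZ}$ its Haar probability measure. For any lattice $M$ of full rank in $K$, let $S(M)\subset G$ be the set of those $a$ such that $F$ does not kill the first non-zero layer of $(M,\psi_a)$.

\begin{lemma}\label{lem:measure}
The set $S(M)$ is non-empty. If $h=3$, it has measure greater than $1/2$.
\end{lemma}

\begin{proof}
If $\psi_a(M,M)\subset\ZZ_p$ and $\psi_a(Fx,y)$ is a unit for some $x,y\in M$, then $a\in S(M)$. We estimate how often this happens.

The module $\cO M$ is free of rank $2$ over $\cO$. Put $J=\omega(\cO M,\cO M)$, and let $s\ge0$ be maximal such that $F(\cO M)\subset\fm^s\cO M$. The determinant of $F$ over $K^+$ is $FV=p$, hence $2s\le e$. The elements $\omega(Fx,y)$ with $x,y\in M$ generate $\fm^sJ$, so one of them, say $z$, is a generator.

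Each class in $G$ has a unique representative $a$ such that $aJ=\fm^j\fd^{-1}$ with $0\le j<e$. Each value of $j$ corresponds to a coset of $\cO^*$, of measure $1/e$. For such $a$ we have $\psi_a(M,M)\subset\ZZ_p$. If $j+s<e$, then $az\notin p\fd^{-1}$, so
\[
\cO\to\FF_p,\qquad c\mapsto\Tr(caz)\bmod p
\]
is a non-zero linear form. It is non-zero on a proportion at least $1-1/p$ of the units. Indeed, either it factors through the residue field, or it is equidistributed on every coset of $\fm$. If $j+s=e-1$ it kills $\fm$, and if moreover the residue field is $\FF_p$ it is non-zero on all the units.

Taking $j=0$ proves the first assertion. Let $h=3$. If $e=1$, the measure is at least $1-1/p\ge2/3$. If $e=3$, then $s\le1$, and the values $j=1-s$ and $j=2-s$ contribute at least $(2-1/p)/3\ge5/9$.
\end{proof}

If $h=2$ there are at most two non-zero layers, and $\psi_a$ is good for $a\in S(M)$ by Lemma~\ref{lem:easy}.

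Let $h=3$, and let $M^*$ be the dual of $M$ for $\psi_1$. The dual for $\psi_a$ is $a^{-1}M^*$, and $(a^{-1}M^*,\psi_a)\simeq(M^*,\psi_{1/a})$. Hence the last non-zero layer of $(M,\psi_a)$ is the first one of $(M^*,\psi_{1/a})$. By Lemma~\ref{lem:measure} there exists $a\in S(M)\cap S(M^*)^{-1}$. For this $a$, neither the first nor the last non-zero layer is killed by $F$. The dimensions of the non-zero layers are $(6)$, $(2,4)$, $(4,2)$ or $(2,2,2)$, and Lemma~\ref{lem:easy} applies in each case.

\subsection{The case $h=4$}

Here $g=4$, $M(A)[1/p]=K$ and $p\equiv\pm1\pmod{24}$. If $K$ is a field, the only slope of $F$ is $1/2$. Otherwise $K$ has two factors of degree $4$. So the slopes are $\{0,1\}$, $\{1/4,3/4\}$ or $\{1/2\}$.

\subsubsection{Slopes $0$ and $1$}
The element $F+V$ is invertible on $M$. Hence $\rk F+\rk V\ge\dim N$ on every layer $N$, and every form is good.

\subsubsection{Slopes $1/4$ and $3/4$}
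The field $K^+$ is totally ramified and $\cO_K=\cO\times\cO$. After ordering the factors, $F^n$ and $V^n$ have valuations $(n,3n)$ and $(3n,n)$. By successive approximation, these elements for $n\ge1$ span $\fm\times\fm$ over $\ZZ_p$. Thus $\bar R$ has index at most $p$ in $\cO_K$, and $M$ is either $\bar R$ or $\cO_K$.

\subsubsection{Slope $1/2$}
The eigenvalues of $u=F^2/p$ are algebraic integers all of whose conjugates have absolute value $1$. So $u$ has finite order $n$. Since $p\ge23$ and $\dim K=8$, we have $p\nmid n$. Therefore $\QQ_p[u]$ is unramified, $x^2-pu$ is Eisenstein over each of its factors, and $\QQ_p[u]$ has degree $4$.

The minimal polynomial of $u$ has rational coefficients, so it is a product of cyclotomic polynomials. Each of them gives a factor of $K$ stable under the involution. Since $K^+$ is a field there is only one, and $n\in\{5,8,10,12\}$. Moreover $\QQ_p[u+u^{-1}]\subset K^+$ is a field. As $2$ and $3$ are squares modulo $p$, this excludes $n=8$ and $n=12$. It also shows that $5$ is not a square modulo $p$, so that $p$ has order $4$ modulo $5$.

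It follows that $K$ is a field with residue field $\kappa=\FF_{p^4}$, and that $K^+$ has residue field $\kappa^+=\FF_{p^2}$. The element $\tau=F(1+u^{-1})$ is a uniformizer of both fields, and $\fd=(\tau)$. The unit $\alpha=F/\tau=u/(1+u)$ generates $\kappa$ over $\FF_p$. We take $\delta=\alpha-\bar\alpha$. Then $\omega$ is unimodular on $\cO_K$, and $\omega(\alpha y,y)=y\bar y$.

Let $U_i\subset\kappa$ be the image of $\tau^{-i}M\cap\cO_K$. Since $M$ is stable under $\tau$ and $F=\alpha\tau$, we have
\[
U_i+\alpha U_i\subset U_{i+1}.
\]
So the dimensions of $U_0,U_1,\dots$ increase strictly until they reach $4$. We call this finite sequence the \emph{type} of $M$. If $U_i=\kappa$, then $\tau^i\cO_K\subset M$.

We use the forms $\psi=\psi_a$ with $a=c\tau^{-m-1}$, $c\in\cO^*$, $m\in\{1,2\}$. The dual of $\cO_K$ is $\tau^m\cO_K$. For $x,y\in\cO_K$ and $i+j=m-1$, the residue of $p\psi(\tau^ix,\tau^jy)$ is
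\[
\langle x,y\rangle=\Tr_{\kappa^+/\FF_p}\bigl(\gamma\,\omega(x,y)\bigr),
\]
where $\gamma$ is the residue of $2cp/\tau^2$. We can choose $\gamma\in(\kappa^+)^*$ freely. This is a symplectic form on $\kappa$, with $\langle\alpha,1\rangle=\Tr\gamma$. For $0\le i<m$ and $M\supset\tau^m\cO_K$ we have
\[
U_i(M^\vee)=U_{m-1-i}(M)^\perp .
\]
The inclusion $\subset$ is clear, and equality follows by comparing indices. There are eight possible types.

\begin{description}
\item[Types $(4)$ and $(1,2,3,4)$] In the first case $M=\cO_K$. In the second case $M=\bar R$, because $\bar R\subset M$ and $U_i(\bar R)$ contains $1,\alpha,\dots,\alpha^i$.

\item[Type $(2,4)$] Take $m=1$. The isotropy of the plane $U_0$ is one linear condition on $\gamma\in\kappa^+$, so it holds for some $\gamma\neq0$. Then $M^\vee=M$.

\item[Type $(1,4)$] Here $M=\ZZ_p+\tau\cO_K$. Take $m=2$ and $\Tr\gamma\neq0$. Since $\tau\cO_K$ is self-dual, we have $pM\subset M^\vee\subset M$, and $M/M^\vee$ has dimension $2$. This is one of the two non-zero layers. It is not killed by $F$, because $\psi(F,1)\notin\ZZ_p$. Apply Lemma~\ref{lem:easy}.

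\item[Type $(1,2,4)$] Take $m=2$ and $\Tr\gamma=0$. The space $U_1$ is spanned by $1,\alpha$, so it is Lagrangian. Since $M=\ZZ_p+(M\cap\tau\cO_K)$, we get $M\subset M^\vee$. The lattice $M^\vee$ has type $(2,3,4)$, and $pM^\vee\subset\tau^2\cO_K\subset M$. So $M^\vee$ has two non-zero layers, one of which is the plane $M^\vee/M$. Choose $y\in M^\vee$ with residue $\alpha\in U_1^\perp$. Then $Fy\notin M$, because $\alpha^2\notin U_1$. By Lemma~\ref{lem:easy}, the form is good for $M^\vee$, hence for $M$.

\item[Type $(1,3,4)$] Take $m=2$. The lattice $M^\vee$ has the same type as $M$. On both of them $p\psi$ is integral, so only the layers $N_{-1},N_0,N_1$ can be non-zero. The form $\psi$ is integral on the sublattice $M\cap\tau\cO_K$ of index $p$, so $\dim N_{-1}\le2$. If $\Tr\gamma\neq0$, then $N_{-1}$ is not killed by $F$.

Apply the same argument to $M^\vee$. We get $\dim N_1\le 2$, and $N_1$ is not killed by $F$ if $\langle\alpha y,y\rangle\neq0$ for a generator $y$ of $U_1^\perp$. If $y_1$ is such a generator for $\gamma=1$, we can take $y=y_1/\gamma$ in general. The condition becomes $\Tr(y_1\bar y_1/\gamma)\neq0$. Each of our two conditions excludes one of the $p+1$ lines of $\kappa^+$. So both hold for some $\gamma$, and Lemma~\ref{lem:easy} applies.

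\item[Types $(3,4)$ and $(2,3,4)$] Taking $m=1$ and $m=2$ respectively, we see that $M^t$ is isomorphic to a lattice of type $(1,4)$ or $(1,2,4)$. So $M^t$ has a good form, and hence $M$ has one.
\end{description}

This completes the proof of Theorem~\ref{thm:sharp}.

\section{Non-liftable K3 surfaces}

In this section we prove Theorem~\ref{thm:K3}. The word lattice now means a free $\ZZ$-module of finite rank with a non-degenerate integral symmetric pairing. A \emph{root} is a vector of square $\pm2$. Let $p>6000$, $k=\bar\FF_p$, and let $\sigma$ be the Frobenius automorphism of $k$.

A K3 surface $Y$ over $k$ is \emph{superspecial} if $N=\NS(Y)$ has rank $22$ and $N^\vee/N\simeq(\ZZ/p)^2$. We need the following results.

\begin{enumerate}[(A)]\setcounter{enumi}{3}
\item (\cite{Ogus79}, \cite[\S1]{RS}.) Superspecial K3 surfaces exist. Every even lattice of signature $(1,21)$ with discriminant group $(\ZZ/p)^2$ is isometric to $N$.

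\item (\cite{Ogus79}.) The map $c_1\colon N/pN\to H^2_{\rm dR}(Y)$ is injective. The kernel of $N\otimes k\to H^2_{\rm dR}(Y)$ is a line $\ell_Y$. It is one of the two isotropic lines of $(pN^\vee/pN)\otimes k$ for the non-degenerate pairing $p^{-1}(x\cdot y)\bmod p$. These two lines are exchanged by $1\otimes\sigma$.

\item (Crystalline Torelli theorem \cite{Ogus83}.) If $Y,Y'$ are superspecial, an isometry $\NS(Y')\to\NS(Y)$ which preserves ample classes and maps $\ell_{Y'}$ to $\ell_Y$ is induced by a unique isomorphism $Y\to Y'$.
\end{enumerate}

Ogus \cite[\S2]{Ogus79} showed that certain line bundles on $Y$ have a singular deformation space. We are going to descend $Y$ to $\FF_p$ in such a way that only the multiples of one such line bundle are Galois invariant. The first step is an averaging argument, of the kind used by Conway and Thompson for unimodular lattices \cite[Chapter II, \S9]{MH}.

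\begin{lemma}\label{lem:rootless}
There is a positive definite even lattice $S$ of rank $21$ and determinant $2p$, without roots, such that the element $w$ of order $2$ of $S^\vee/S$ satisfies $w^2\equiv p/2\pmod{2\ZZ}$.
\end{lemma}

\begin{proof}
First we ignore the roots. The finite quadratic form on $\ZZ/2$ with value $p/2$ has signature $1$ if $p\equiv1\pmod4$, and $-1$ otherwise. The two forms on $\ZZ/p$ have signatures $0,4$ in the first case, and $2,6$ in the second. So in both cases one of the orthogonal sums has signature $5\equiv21\pmod 8$. By \cite[Corollary 1.10.2]{Nikulin}, it is the discriminant form of a positive definite even lattice of rank $21$.

Put $Q(x)=x^2/2$. By Siegel's theorem \cite{Siegel}, the weighted average of the number of roots over the genus of this lattice is
\[
\frac{(2\pi)^{21/2}}{\Gamma(21/2)\sqrt{2p}}\prod_{l\text{ prime}}\delta_l,\qquad
\delta_l=\lim_{a\to\infty}l^{-20a}\,\#\{x\bmod l^a\mid Q(x)\equiv1\}.
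\]
The determinant is squarefree. Hence, for every $l$ including $2$, we can write $Q=Q_0\oplus cz^2$ over $\ZZ_l$, where $Q_0$ has rank $20$ and its bilinear form is unimodular. The primitive Gauss sums of $Q_0$ modulo $l^b$ have absolute value $l^{10b}$. Counting with characters, for every $m$ we get
\[
l^{-19a}\,\#\{x\bmod l^a\mid Q_0(x)\equiv m\}\le\sum_{b\ge0}l^b\,l^{-10b}=(1-l^{-9})^{-1}.
\]
Summing over $z$ gives $\prod_l\delta_l\le\zeta(9)<1.003$. Since $(2\pi)^{21/2}/\Gamma(21/2)<212.2$, the average is less than $213/\sqrt{2p}<2$. Roots come in pairs, so some lattice in the genus has none. It has the same discriminant form.
\end{proof}

\begin{proposition}\label{prop:twist}
There is a K3 surface $X$ over $\FF_p$ with the following properties. The surface $X_k$ is superspecial, and the Galois invariant part of $N=\NS(X_k)$ is generated by a primitive class $L\in pN^\vee$.
\end{proposition}

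\begin{proof}
Let $L$ be a vector of square $2p$. Let $N$ be the lattice generated by $\ZZ L\oplus S(-1)$ and by $L/2+w$, where $S,w$ are as in Lemma~\ref{lem:rootless}. It is even, of signature $(1,21)$, with discriminant group $(\ZZ/p)^2$. The vector $L$ is primitive, belongs to $pN^\vee$, and has orthogonal complement $S(-1)$.

By (D) we can identify $N$ with $\NS(Y)$, where $Y$ is superspecial. No root is orthogonal to $L$. After changing the identification by a sign and by reflections in $(-2)$-classes, we may therefore assume that $L$ is ample.

Let $\iota$ be the involution which fixes $L$ and acts by $-1$ on $S(-1)$. It preserves $N$, because $2w\in S$. It preserves the ample cone, which is the chamber containing $L$. On the plane $pN^\vee/pN$ it is the reflection fixing the non-isotropic vector $L$, so it exchanges the two isotropic lines over $k$.

The conjugate surface $Y^\sigma$ has the same N\'eron--Severi lattice and ample cone as $Y$, and its line is $(1\otimes\sigma)\ell_Y$. By (E) and (F), the isometry $\iota$ is induced by an isomorphism $Y\to Y^\sigma$. Equivalently, there is an automorphism $\varphi$ of the scheme $Y$, semilinear with respect to $\sigma$, which acts on $N$ as $\iota$.

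Choose an even $m$ and a model $Y_0$ of $Y$ over $\FF_{p^m}$ on which all the classes of $N$ are defined. Both $\varphi^m$ and $1_{Y_0}\otimes\sigma^m$ act trivially on $N$. They are equal by the uniqueness in (F). Thus $\varphi$ defines a Galois descent datum on the projective surface $Y_0$. The resulting surface $X$ over $\FF_p$ has Frobenius acting on $N$ by $\iota$, and $N^\iota=\ZZ L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Let $X$ and $L$ be as in Proposition~\ref{prop:twist}, and put $Y=X_k$. The group $\Pic X$ is a non-zero subgroup of $\ZZ L$.

Suppose that $X$ is the special fibre of a smooth proper algebraic space $\mathcal X$ over $\ZZ_p$. The generic fibre is a smooth proper surface, hence projective. An ample line bundle on it extends to $\mathcal X$, which is regular. Its restriction to $X$ has positive square, so its class is $nL$ with $n\neq0$.

Complete $\mathcal X$ along $X$ and extend scalars to $W=W(k)$. This gives a Hodge filtration $\Fil^2\subset\Fil^1$ of $H=H^2_{\rm crys}(Y/W)$ by direct summands, lifting the Hodge filtration of $H^2_{\rm dR}(Y)$. The crystalline Frobenius $\Phi$ satisfies $\Phi(\Fil^i)\subset p^iH$ for $i=1,2$, since $p>2$ \cite{Mazur}. Let $c\in H$ be the Chern class of $L$, so that $\Phi(c)=pc$. Since $nL$ lifts, we have $nc\in\Fil^1$ \cite[\S3]{BO}, and hence $c\in\Fil^1$.

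By (E), the Chern classes span a subspace of dimension $21$ of $H^2_{\rm dR}(Y)$, which must be $\Fil^1H^2_{\rm dR}(Y)$. Since $L\in pN^\vee$, the reduction of $c$ is orthogonal to this subspace. It therefore lies in $\Fil^2H^2_{\rm dR}(Y)$, and $c\in\Fil^2+p\Fil^1$. It follows that
\[
pc=\Phi(c)\in p^2H .
\]
So $c\in pH$. This contradicts the injectivity in (E), because $L$ is primitive.
\end{proof}

\section{Table of the non-liftable varieties}

\renewcommand{\arraystretch}{1.4}
\begin{center}
\begin{tabular}{|| c | c | c ||}
\hline
Variety & Primes & Characteristic polynomial\\
\hline\hline
abelian, odd $g\ge5$ & all & $x^{2g}+p^2x^g+p^g$\\
\hline
abelian, $g=4$ & $p\equiv\pm3\pmod 8$ & $x^8+p^4$\\
\hline
abelian, $g=4$ & $p\equiv\pm5\pmod{12}$ & $x^8-p^2x^4+p^4$\\
\hline
K3 surface & $p>6000$ & $(x-p)(x+p)^{21}$\\
\hline
\end{tabular}
\end{center}

\subsection*{Notation}
The last column is the characteristic polynomial of Frobenius, on $H^1$ for abelian varieties and on $H^2$ for the K3 surface. In the first three rows it determines an isogeny class, and the non-liftable member is the one constructed in Proposition~\ref{prop:non}. Examples of even dimension $g\ge6$ are obtained from the first row by taking a product with an elliptic curve.

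\end{document}
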